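\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fL}{\mathfrak L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\Oi}{\Omega_\infty}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ran}{Ran}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
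\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\title[Conformal invariance of impurity models]{Infra-red conformal invariance of fermionic impurity models at arbitrary coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We consider a finite quantum system interacting locally with free fermions at zero temperature, as in the Anderson model or the multi-channel Kondo model. We prove that every infra-red scaling limit of every even ground state is a conformal boundary condition. That is, all joint correlation functions of the incoming and outgoing fields are M\"obius invariant, and the incoming and outgoing stress tensors coincide. This is the basic assumption of the theory of Affleck and Ludwig. The interaction may have any strength, no symmetry or integrability is required, and the band structure is arbitrary away from the Fermi level. Scaling limits exist along subsequences; we do not show that they are unique.
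\end{abstract}

\maketitle

\section{Introduction}

\noindent
The subject of this article is the low-energy behavior of quantum impurities in metals. A typical model is the multi-channel Kondo Hamiltonian
\begin{equation}\label{kondo}
-\sum_{\alpha=1}^M\sum_{j\ge1}\big(c^*_{j,\alpha}c_{j+1,\alpha}+c^*_{j+1,\alpha}c_{j,\alpha}\big)
+\lambda\,\mathbf S\cdot\sum_{\alpha=1}^Mc^*_{1,\alpha}\,\boldsymbol\sigma\,c_{1,\alpha},
\end{equation}
where the $c_{j,\alpha}$ are two-component Fermi operators and $\mathbf S$ is a spin. More generally, we add to a quadratic Hamiltonian an arbitrary even polynomial in the Fermi operators of finitely many orbitals. Far from the impurity such a system consists of an incoming and an outgoing free field, and one wants to know how these are related at large distances and times. The relation is not expected to be linear in general \cite{NB}.

Affleck and Ludwig \cite{Af,AL1,AL2} proposed that, whatever the impurity is, it turns into a conformally invariant boundary condition in the sense of Cardy \cite{Ca}. Much of the present theory of non-Fermi liquid impurities is derived from this hypothesis. We prove it here for the ground state, in the following form. In every infra-red scaling limit, all mixed correlation functions of the two fields are M\"obius invariant (Theorem~\ref{thm-moebius}), and the gluing condition $T=\overline T$ for the stress tensor holds as an operator identity (Theorem~\ref{thm-gluing}).

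The classical evidence for the hypothesis comes from the numerical renormalization group \cite{Wi} and from models solvable by the Bethe ansatz \cite{AFL,TW}. General arguments have been given for continuum field theories whose bulk is exactly conformal. Friedan and Konechny derived a gradient formula for the boundary entropy \cite{FK1}. In \cite{FK2} they asked whether every boundary becomes critical in the infra-red, and they reduced this to unproved assumptions on the conformal charges far from the boundary and on the limiting theory. Whether scale invariance of a boundary implies conformal invariance is discussed in \cite{Na}. An entropic monotonicity theorem is due to Casini, Salazar Landea and Torroba \cite{CST}, and lower bounds on the boundary entropy are derived in the recent preprint \cite{Ent}. Inserted into the gradient formula, such a bound controls one two-point function, that of the trace of the stress tensor. On the mathematical side, the Kondo flow has been constructed in a hierarchical model \cite{BGJ}, and there are structural and algorithmic results on general impurity ground states \cite{ABC,BG}. We know of no earlier proof of conformal invariance which starts from a general microscopic impurity Hamiltonian.

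It should be noted that unitarity and causality alone do not suffice. Infinitely many non-interacting levels of widths $2^{-j}$, passed one after the other, have the scattering amplitude $S(\ve)=\prod_{j\ge0}(\ve-i2^{-j})/(\ve+i2^{-j})$. It satisfies $S(\ve/2)/S(\ve)\to-1$ as $\ve\to0$, which is a limit cycle. The finiteness of the impurity enters our proof at one point: on the algebra generated by the impurity \emph{and} all incoming fields, the ground state is given by a density matrix in Fock space, and the same is true with outgoing fields. No such statement is needed, or expected, for the full algebra.

Several questions remain open. We do not exclude that the correlation functions drift, ever more slowly, along a family of conformal boundary conditions, so the limit might depend on the sequence of scales. We do not determine which boundary condition a given Hamiltonian selects, and a limit may be a mixture of several. Positive temperatures are not treated.

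\smallskip

\noindent
\emph{Plan of the article and origin of the methods.}
Section~\ref{sec-model} contains the definitions and the results. In Section~\ref{sec-lead} we split the fermions into a chiral lead and gapped modes and study the M{\o}ller morphisms, as in \cite{Ro}. The Fock property just mentioned is proved in Section~\ref{sec-half}. There we use the pull-through method of non-relativistic QED \cite{BFS,Fr}; as in \cite{KMS}, a bound on the particle number is read off from a formula for an annihilation operator applied to the ground state. For impurities such formulas also appear in \cite{ABC}. The idea of comparing the interacting and the free ground state on the incoming light ray is taken from \cite{CST}. In Section~\ref{sec-exchange} we derive an exchange relation, which says that the modular group of an interval acts geometrically on both limit fields. This gives M\"obius invariance. The link between modular groups and conformal symmetry goes back to \cite{HL,Wa}, and our use of scale-dependent families of observables follows \cite{BV}. Section~\ref{sec-gluing} deduces the gluing condition from the same relation. Appendix~\ref{app} collects facts about the free chiral field.

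\smallskip

\noindent
\emph{Notation.}
Scalar products are linear in the second argument, $\{X,Y\}=XY+YX$, and $\Ad w(X)=wXw^*$. The letter $c$ denotes constants that depend only on the model. We put $\hat f(\ve)=(2\pi)^{-1/2}\int e^{i\ve x}f(x)\,dx$.

\section{The model and the main results}\label{sec-model}

\noindent
We use the self-dual (Majorana) formalism \cite{Ar}. Let $\fh$ be a separable Hilbert space with a conjugation $f\mapsto\bar f$. The $C^*$-algebra $\fA=\fA(\fh)$ is generated by elements $\psi(f)$, linear in $f\in\fh$, with
\begin{equation}\label{car}
\psi(f)^*=\psi(\bar f),\qquad\{\psi(f)^*,\psi(g)\}=\la f,g\ra .
\end{equation}
Thus $\|\psi(f)\|\le\|f\|$. Let $h$ be a self-adjoint operator such that $e^{ith}$ commutes with the conjugation. The free dynamics is $\tau^0_t(\psi(f))=\psi(e^{ith}f)$. Energies are measured from the Fermi level.

\begin{hypothesis}\label{hyp}
(i) The kernel of $h$ is finite-dimensional. For some $\ve_0>0$ and $n\ge1$, the spectral subspace of $h$ for $\{0<|\ve|<\ve_0\}$ is identified with $\fh_0=L^2((-\ve_0,\ve_0),\CC^n)$ in such a way that $h$ is multiplication by $\ve$ and the conjugation maps $f(\ve)$ to $\overline{f(-\ve)}$.

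(ii) $V=V^*$ is an even polynomial in $\psi(g_1),\dots,\psi(g_N)$, where $g_j=\bar g_j\in\fh$ and the component of $g_j$ in $\fh_0$ is a $C^2$ function on $(-\ve_0,\ve_0)$.
\end{hypothesis}

\begin{example}\label{ex}
Ordinary fermions with one-particle Hamiltonian $k$ on $\mathfrak k$ correspond to $\fh=\mathfrak k\oplus\bar{\mathfrak k}$, $h=k\oplus(-\bar k)$ and $\psi(f\oplus\bar g)=c^*(f)+c(g)$. Each channel at the Fermi level contributes $2$ to $n$. A half-line chain with chemical potential $\mu\in(-2,2)$ has the energies $\ve=-2\cos q-\mu$ and the eigenfunctions $\sin(jq)/\sqrt{\pi\sin q}$. These are smooth in $\ve$ near $0$, so all finitely supported orbitals are admissible. In any dimension it suffices that the spectral measures of the orbitals have a positive definite $C^2$ matrix density near the Fermi level: one restricts to their cyclic subspace and represents them by the square root of that density.

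Impurity orbitals are put into $\ker h$, and their energies and hybridizations into $V$. A $d$-level system is the one-particle sector of $d$ such orbitals; the other sectors are excluded by adding to $V$ a large multiple of the projection onto them. This covers \eqref{kondo} for all $M$, $\lambda$ and spins, as well as multi-orbital Anderson models and interacting quantum dots with finitely many leads.
\end{example}

Hypothesis~\ref{hyp} is assumed throughout. Let $\tau$ be the dynamics whose generator is that of $\tau^0$ plus $i[V,\cdot\,]$. We fix an \emph{even ground state} $\omega$. This is a $\tau$-invariant state which vanishes on odd elements and in whose GNS representation $(\cH,\Omega)$ we have $\tau_t=\Ad e^{itH}$, $H\Omega=0$ and $H\ge0$. Such states are obtained by averaging a zero-temperature limit point of KMS states over the parity \cite[Sections 5.3, 5.4]{BR}. The incoming ($-$) and outgoing ($+$) fields are the norm limits
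\begin{equation}\label{inout}
\psi_\pm(f)=\lim_{t\to\pm\infty}\tau_t\big(\psi(e^{-ith}f)\big),\qquad f\in\fh_0 .
\end{equation}

Next we describe the free chiral field. Put $\fl=L^2(\R,\CC^n)$, with complex conjugation, and let $\fl(J)$ consist of the functions vanishing outside $J\subset\R$. Let $P$ be the projection onto the functions with $\hat f$ supported in $(-\infty,0]$, and $Q=1-P$. We write $\fL=\fA(\fl)$ and $\fL(J)=\fA(\fl(J))$. The vacuum $\omega_0$ on $\fL$ has the Fock representation $(\cF,\pi_0,\Omega_0)$, determined by $\pi_0(\psi(Pf))\Omega_0=0$. Put $\cL(J)=\pi_0(\fL(J))''$.

For $f\in\fl$ and a length scale $R\ge1$, we define $f^R\in\fh_0$ by $f^R(\ve)=R^{1/2}\hat f(R\ve)$. The rescaled correlation functions are
\begin{equation}\label{WR}
W^R_\sigma(f_1,\dots,f_k)=\omega\big(\psi_{\sigma_1}(f_1^R)\cdots\psi_{\sigma_k}(f_k^R)\big),\qquad\sigma\in\{+,-\}^k .
\end{equation}

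\begin{proposition}\label{prop-limit}
The limits \eqref{inout} exist. Every sequence of scales tending to infinity has a subsequence $(R_j)$ along which all functions \eqref{WR} converge. For every such $(R_j)$ there are two representations $\Psi_+,\Psi_-$ of the relations \eqref{car} over $\fl$ on one Hilbert space $\cK$, with a jointly cyclic unit vector $\Oi$, such that
\begin{equation}\label{W}
W_\sigma(f_1,\dots,f_k):=\lim_jW^{R_j}_\sigma(f_1,\dots,f_k)=\la\Psi_{\sigma_1}(f_1)\cdots\Psi_{\sigma_k}(f_k)\ra ,
\end{equation}
where $\la Y\ra=\la\Oi,Y\Oi\ra$. Moreover:

(i) $\Psi_\pm(Pf)\Oi=0$. The translations $\Psi_\pm(f)\mapsto\Psi_\pm(f(\cdot-t))$ are implemented by one unitary group with non-negative generator, which fixes $\Oi$.

(ii) $\{\Psi_+(f),\Psi_-(g)\}=0$ if $f\in\fl((-\infty,t))$ and $g\in\fl((t,\infty))$ for some $t$.

(iii) If $f$ is supported in $\{\pm x\ge0\}$ and $t\in\R$, then
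\[
\big\|\tau_{Rt}(\psi(f^R))-\psi_\mp(f(\cdot-t)^R)\big\|\to0,\qquad R\to\infty.
\]
\end{proposition}

\begin{proof}
See the end of Section~\ref{sec-lead}.
\end{proof}

We call $(\cK,\Oi,\Psi_\pm)$ an \emph{infra-red limit} of $\omega$. By (iii), it describes the interacting Heisenberg fields at distances and times of order $R$. The limit theory lives on the half-plane $\{(t,r):r>0\}$, with left mover $\Psi_-(t+r)$ and right mover $\Psi_+(t-r)$, and (ii) expresses its locality.

An increasing diffeomorphism $\rho$ between intervals acts on test functions by
\[
(u(\rho)f)(\rho(x))=\rho'(x)^{-1/2}f(x).
\]

\begin{theorem}[\textbf{M\"obius invariance}]\label{thm-moebius}
Let $K$ be a compact interval and let $m(x)=(m_1x+m_2)/(m_3x+m_4)$ be a real M\"obius transformation with $m_1m_4-m_2m_3=1$ and no pole in $K$. In every infra-red limit, for all $k$, all $\sigma\in\{+,-\}^k$ and all $f_1,\dots,f_k\in\fl(K)$,
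\[
W_\sigma(u(m)f_1,\dots,u(m)f_k)=W_\sigma(f_1,\dots,f_k).
\]
\end{theorem}

\begin{proof}
See Subsection~\ref{ssec-moebius}.
\end{proof}

Two independent free fields would also have this property. A boundary condition must in addition return all the energy it receives, without delay. For real $\vp\in C_0^\infty(\R)$, let
\[
T(\vp)=\frac i2\sum_{\nu=1}^n\int\vp(x):\!\psi_\nu(x)\,\partial_x\psi_\nu(x)\!:dx
\]
be the stress tensor, a self-adjoint operator in $\cF$. Let $\rho_s$ be the flow of the vector field $\vp$. Then $e^{isT(\vp)}$ implements $u(\rho_s)$, and it belongs to $\cL(I)$ if $\vp\in C_0^\infty(I)$; see Appendix~\ref{app}.

\begin{theorem}[\textbf{Gluing condition}]\label{thm-gluing}
In every infra-red limit and for every bounded open interval $I$, the maps $\pi_0(\psi(f))\mapsto\Psi_\pm(f)$ extend to faithful normal representations $\iota_\pm$ of $\cL(I)$ on $\cK$. For all real $\vp\in C_0^\infty(I)$ and $s\in\R$,
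\begin{equation}\label{gluing}
\iota_+\big(e^{isT(\vp)}\big)=\iota_-\big(e^{isT(\vp)}\big).
\end{equation}
In particular, the two fields share one Virasoro algebra of central charge $n/2$, and the unitary \eqref{gluing} maps $\Psi_\pm(f)$ to $\Psi_\pm(u(\rho_s)f)$ for both signs.
\end{theorem}

\begin{proof}
See Section~\ref{sec-gluing}.
\end{proof}

The first part of the following corollary involves no subsequences. Applied to dilations, it excludes limit cycles. The second part says that elastic scattering becomes independent of the energy.

\begin{corollary}\label{cor}
(i) For $m$ and $f_1,\dots,f_k$ as in Theorem~\ref{thm-moebius},
\[
\lim_{R\to\infty}\big(W^R_\sigma(u(m)f_1,\dots,u(m)f_k)-W^R_\sigma(f_1,\dots,f_k)\big)=0 .
\]
(ii) In every infra-red limit there is a constant real $n\times n$ matrix $S$ with $\|S\|\le1$ and $\la\Psi_+(f)^*\Psi_-(g)\ra=\la f,SQg\ra$.
\end{corollary}

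\begin{proof}
Part (i) follows from Proposition~\ref{prop-limit} and Theorem~\ref{thm-moebius} by passing to subsequences. By Lemma~\ref{le-support} below, $\la\{\Psi_+(f)^*,\Psi_-(g)\}\ra=\la f,Sg\ra$ defines a real contraction $S$ on $\fl$ which leaves every $\fl(I)$ invariant. So $S$ is multiplication by a matrix function, which is constant by translation invariance. Finally, $\la\Psi_+(f)^*\Psi_-(g)\ra=\la\{\Psi_+(f)^*,\Psi_-(Qg)\}\ra$.
\end{proof}

\begin{remark}
We do not claim that $S$ is orthogonal. For the antiferromagnetic two-channel Kondo model with spin $1/2$ the predicted value is $S=0$ \cite{AL2}.
\end{remark}

\section{Reduction to a chiral lead}\label{sec-lead}

\noindent
We first add some decoupled fermions. Put $\delta=\ve_0/2$ and add to $\fh$ the space $L^2(\{|\ve|>\delta\},\CC^n)$, with $h$ and the conjugation acting as on $\fh_0$. If $\dim\ker h$ is odd, we also add one zero mode. We keep $V$, and we extend $\omega$ by taking the graded tensor product with an even quasi-free ground state of the new modes. The result is an even ground state with the same functions \eqref{WR}. We keep the symbols $\fh,h,\fA,\omega$ for the enlarged system. Since $\fA$ is simple, we identify it with its image in the GNS representation. Let $\Gamma$ be the unitary which implements the parity and fixes $\Omega$.

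Choose an even $\chi\in C_0^\infty((-\ve_0,\ve_0),[0,1])$ with $\chi=1$ on $[-\delta,\delta]$. The isometry
\[
\fl\ni f\mapsto\chi\hat f\oplus\sqrt{1-\chi^2}\,\hat f\in\fh_0\oplus L^2(\{|\ve|>\delta\},\CC^n)
\]
respects the conjugations and intertwines translations with $e^{ith}$. We use it to regard $\fl$ as a subspace of $\fh$, and we write $\fh=\fd\oplus\fl$. Then the following holds.
\begin{enumerate}
\item[(a)] On $\fl$ we have $(e^{ith}f)(x)=f(x-t)$.
\item[(b)] On $\fd$, the operator $h$ has a kernel of finite even dimension and no other spectrum in $(-\delta,\delta)$.
\item[(c)] The component $g_j'$ of $g_j$ in $\fl$ satisfies $\|1_{\{|x|\ge r\}}g_j'\|\le c(1+r)^{-2}$ for $r\ge0$, because its Fourier transform is $C^2$ and compactly supported.
\end{enumerate}
Thus band edges and all other singularities have been moved into $\fd$, which we treat as a part of the impurity. We put
\[
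\fB(J)=\fA(\fd\oplus\fl(J)),\qquad\cB(J)=\fB(J)'',\qquad f_R(x)=R^{-1/2}f(x/R).
\]
As $\chi=1$ near $0$, we have $\|f_R-f^R\|\to0$. So $f^R$ may be replaced by $f_R$ in all limits $R\to\infty$.

\begin{lemma}\label{le-moller}
(i) For $X\in\fL$ the norm limits $\gamma_\pm(X)=\lim_{t\to\pm\infty}\tau_t\tau^0_{-t}(X)$ exist. They satisfy $\tau_t\gamma_\pm=\gamma_\pm\tau_t^0$ and $\omega\circ\gamma_\pm=\omega_0$.

(ii) For every $\ell\in\R$ there are unitaries $w^\pm_\ell\in\fA$ such that $\gamma_-=\Ad w^-_\ell$ on $\fL((\ell,\infty))$ and $\gamma_+=\Ad w_\ell^+$ on $\fL((-\infty,-\ell))$. If $\ell>0$, then $\|w_\ell^\pm-1\|\le c/\ell$.

(iii) For all $t,r>0$ there is a unitary $z\in\fA$ with $\|z-1\|\le c/r$ and
\[
\tau_t\big(\fB((-t-r,r))\big)=z\,\fB((-r,t+r))\,z^*.
\]
\end{lemma}

\begin{proof}
Let $V(t)=\tau_t^0(V)$, and solve $\dot U_t=iU_tV(t)$, $U_0=1$. Then $\tau_t=\Ad U_t\circ\tau_t^0$. We may assume that the polynomial defining $V$ is formally self-adjoint. For an interval $J$, let $V^J(t)$ be obtained from $V(t)$ by multiplying the $\fl$-components of the vectors $e^{ith}g_j$ with $1_J$. This is an even self-adjoint element of $\fB(J)$, so the corresponding propagator $U^J_t$ is an even unitary in $\fB(J)$. By (a) and (c),
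\begin{equation}\label{cook}
\Big\|\frac d{dt}\,U_t(U_t^J)^*\Big\|=\|V(t)-V^J(t)\|\le c\,\big(1+\dist(t,\R\setminus J)\big)^{-2}.
\end{equation}
For (iii), take $J=(-r,t+r)$ and $z=U_t(U_t^J)^*$, and integrate \eqref{cook} over $[0,t]$.

For $J=(-\infty,\ell)$, the limit $w_\ell^-=\lim_{t\to-\infty}U_t(U_t^J)^*$ exists by \eqref{cook} and obeys the stated bound. Since $U_t^J$ commutes with $\fL((\ell,\infty))$, we get $\Ad U_t\to\Ad w^-_\ell$ on this algebra. The case $t\to+\infty$ is treated with $J=(-\ell,\infty)$. This proves (ii) and, by density, the existence of $\gamma_\pm$. The intertwining relation is immediate. It shows that the bounded maps $f\mapsto\gamma_\pm(\psi(f))\Omega$ intertwine $e^{ith}$ with $e^{itH}$. Since $H\ge0$, they vanish on $\Ran P$. Hence $\omega\circ\gamma_\pm=\omega_0$.
\end{proof}

In accordance with \eqref{inout} we write $\psi_\pm(f)=\gamma_\pm(\psi(f))$ for $f\in\fl$. Part (ii) of the lemma and an approximation argument give
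\begin{equation}\label{far}
\lim_{R\to\infty}\|\psi_\mp(f_R)-\psi(f_R)\|=0\quad\text{if $f$ is supported in }\{\pm x\ge0\}.
\end{equation}
Since $V$ is even, there are $B_1,\dots,B_N\in\fA$ with
\begin{equation}\label{comm}
[V,\psi(f)]=\sum_j\la g_j,f\ra B_j,\qquad f\in\fh .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop-limit}]
For smooth, compactly supported $f\in\fh_0$ we have $\la g_j,e^{-ith}f\ra=O(t^{-2})$. So \eqref{comm} and Cook's argument give \eqref{inout}, which extends to $\fh_0$ by continuity. The forms $W^R_\sigma$ are bounded by $\prod\|f_i\|$, and a diagonal argument yields a convergent subsequence $(R_j)$.

Consider the $C^*$-algebra of all bounded families $Y=(Y_R)_{R\ge1}$ of operators on $\cH$. The limit of $\la\Omega,Y_{R_j}\Omega\ra$ along a fixed free ultrafilter is a state on it. Let $(\widehat\cK,\Oi)$ be the GNS representation, let $\Psi_\pm(f)$ be the image of $(\psi_\pm(f_R))_R$, and let $\cK\subset\widehat\cK$ be the closed subspace generated from $\Oi$ by these fields. Then \eqref{W} holds.

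We have $\tau_{Rt}(\psi_\pm(f_R))=\psi_\pm(f(\cdot-t)_R)$. Hence the $W_\sigma$ are translation invariant, and the translations are implemented by a strongly continuous group. Its matrix elements between polynomial vectors are bounded pointwise limits of matrix elements of $e^{iRtH}$, so its generator is non-negative. Together with Lemma~\ref{le-moller}(i) this gives (i). Parts (ii) and (iii) follow from \eqref{far}, first for $t=0$ and then by translation.
\end{proof}

An infra-red limit is determined by its correlation functions up to unitary equivalence. From now on we fix one, realized inside $\widehat\cK$ as above.

\section{The ground state on a half-line}\label{sec-half}

\noindent
We show that $\omega$ is a Fock space state on $\fB(J)$ for every half-line $J$. We begin with the modes in $\fd$.

\begin{lemma}\label{le-gapped}
There are a Fock representation $\psi_\fd$ of $\fA(\fd)$ on a space $\cF_\fd$, with parity operator $\Gamma_\fd$, and an $\fL$-invariant closed subspace $\cH'\subset\cH$, such that $\cH\cong\cF_\fd\otimes\cH'$ and
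\begin{equation}\label{tensor}
\psi(e\oplus f)\cong\psi_\fd(e)\otimes1+\Gamma_\fd\otimes\psi(f)|_{\cH'},\qquad e\in\fd,\ f\in\fl .
\end{equation}
\end{lemma}

\begin{proof}
Let $\Pi$ project onto the spectral subspace of $h|_\fd$ for $(-\infty,-\delta]$. If $e\in\Ran\Pi$ lies in the domain of $h$, then $H\psi(e)\Omega=\psi(he)\Omega+[V,\psi(e)]\Omega$. Therefore
\[
\frac d{ds}\,e^{-sH}\psi(e^{sh}e)\Omega=-e^{-sH}[V,\psi(e^{sh}e)]\Omega .
\]
We integrate and use \eqref{comm}. By continuity we obtain, for all $e\in\Ran\Pi$,
\[
\psi(e)\Omega=\sum_j\int_0^\infty\la e^{sh}\Pi g_j,e\ra\,e^{-sH}B_j\Omega\,ds .
\]
For an orthonormal basis $(e_i)$ of $\Ran\Pi$, Minkowski's inequality now gives
\[
\Big(\sum_i\|\psi(e_i)\Omega\|^2\Big)^{1/2}\le\delta^{-1}\sum_j\|g_j\|\,\|B_j\|<\infty .
\]
Add finitely many vectors from $\ker h$, so that the $e_i$ and $\bar e_i$ together form an orthonormal basis of $\fd$. The $c_i=\psi(e_i)$ are then standard annihilation operators with $\sum_i\omega(c_i^*c_i)<\infty$.

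Consider the joint spectral projection of the $c_i^*c_i$ onto the configurations with finitely many occupied modes. It fixes $\Omega$ and commutes with all fields, so it equals $1$. Hence $\cH$ is the orthogonal sum of the spaces $c_{i_1}^*\cdots c_{i_k}^*\cH'$, where $i_1<\dots<i_k$ and $\cH'=\bigcap_i\ker c_i$. The fields over $\fl$ anticommute with all $c_i$ and $c_i^*$, and \eqref{tensor} follows.
\end{proof}

\begin{lemma}\label{le-normal}
For every open half-line $J$, the representation of $\fL(J)$ on $\cH$ is equivalent to a subrepresentation of $\pi_0|_{\fL(J)}\otimes1$ on $\cF\otimes\ell^2$.
\end{lemma}

\begin{proof}
Call a positive functional on $\fL(J)$ normal if it is given by a positive trace class operator on $\cF$. These functionals form a norm closed cone. The cone is stable under $\phi\mapsto\phi(A^*\cdot A)$, $A\in\fL(J)$, and under the parity, and it contains every positive functional dominated by one of its elements. Consequently, the vectors of $\cH$ which define normal functionals form a closed subspace $\cH_1$, invariant under $\fL(J)$, under its commutant, and under $\Gamma$.

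If $f\in\fh$ is orthogonal to $\fl(J)$, then $\Gamma\psi(f)$ lies in that commutant. So $\cH_1$ is invariant under all of $\fA$. By Lemma~\ref{le-moller}(i) and (ii), there is a unitary $w\in\fA$ such that $w^*\Omega$ defines the state $\omega_0$ on $\fL(J)$. This vector is cyclic for $\fA$, whence $\cH_1=\cH$. Finally, decompose $\cH$ into countably many cyclic subspaces for $\fL(J)$, and recall that every normal functional is a vector functional on $\cF\otimes\ell^2$.
\end{proof}

\begin{proposition}\label{prop-fock}
For every open half-line $J$ there is a state $\tilde\omega$ on $\fA$ which agrees with $\omega$ on $\fB(J)$ and whose restriction to the whole algebra $\fL$ is given by a density matrix on $\cF$.
\end{proposition}

\begin{proof}
By Lemma~\ref{le-normal} there is an isometry $\Theta:\cH'\to\cF\otimes\ell^2$ which intertwines the actions of $\fL(J)$. Represent $\fA$ on $\cF_\fd\otimes\cF\otimes\ell^2$ by
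\[
\psi(e\oplus f)\mapsto\psi_\fd(e)\otimes1\otimes1+\Gamma_\fd\otimes\pi_0(\psi(f))\otimes1 .
\]
By \eqref{tensor}, $1\otimes\Theta$ intertwines the actions of $\fB(J)$. Let $\tilde\omega$ be the state defined by the vector $(1\otimes\Theta)\Omega$.
\end{proof}

\section{The exchange relation and M\"obius invariance}\label{sec-exchange}

\subsection{Localized families}

Let $I=(a,b)$ be bounded and $|I|=b-a$. We say that a bounded family $(Y_R)$ of operators on $\cH$ is \emph{localized in $I$} if
\begin{equation}\label{loc-in}
\lim_{r\to\infty}\limsup_{R\to\infty}\dist\big(\tau_{-aR}(Y_R),\,\cB((-r,|I|R+r))\big)=0,
\end{equation}
with the distance taken in norm. By Lemma~\ref{le-moller}(iii) with $t=|I|R$, this is equivalent to
\begin{equation}\label{loc-out}
\lim_{r\to\infty}\limsup_{R\to\infty}\dist\big(\tau_{-bR}(Y_R),\,\cB((-|I|R-r,r))\big)=0 .
\end{equation}
Condition \eqref{loc-in} expresses $Y_R$ through the impurity at time $aR$ and the fields that arrive during $RI$. Condition \eqref{loc-out} expresses it through the impurity at time $bR$ and the fields that have left during $RI$.

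The families localized in $I$ form a $*$-algebra. Let $\cN(I)$ be the von Neumann algebra on $\widehat\cK$ generated by their images. It contains $\Psi_+(f)$ and $\Psi_-(f)$ for all $f\in\fl(I)$. This follows from \eqref{far}, combined with \eqref{loc-out} for $\Psi_+$ and with \eqref{loc-in} for $\Psi_-$. Let $C_I=1_IP1_I$, regarded as an operator on $\fl(I)$.

\begin{proposition}[\textbf{Exchange relation}]\label{prop-exchange}
For all $Y\in\cN(I)$, all $f\in\fl(I)$, and both signs,
\begin{equation}\label{exchange}
\la Y\,\Psi_\pm(C_If)\ra=\la\Psi_\pm((1-C_I)f)\,Y\ra .
\end{equation}
\end{proposition}

\begin{proof}
By weak continuity we may assume that $Y$ is the image of a family localized in $I$. Since $\omega$ is invariant, we may shift the time so that $a=0$ in the case of $\Psi_-$, and $b=0$ in the case of $\Psi_+$. By \eqref{far} we may then replace $\psi_\pm$ by $\psi$. In view of \eqref{loc-in} or \eqref{loc-out}, respectively, and of Kaplansky's density theorem, it suffices to prove the following. For fixed $r$,
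\[
\Delta_R(X):=\omega\big(X\,\psi((C_If)_R)\big)-\omega\big(\psi(((1-C_I)f)_R)\,X\big)
\]
tends to zero as $R\to\infty$, uniformly for $X$ in the unit ball of $\fB((aR-r,bR+r))$. As $\omega$ is even, we may take $X$ to be odd.

All operators in $\Delta_R(X)$ belong to $\fB(J)$, where the half-line $J=(-r,\infty)$ or $J=(-\infty,r)$ does not depend on $R$. We may therefore replace $\omega$ by the state $\tilde\omega$ of Proposition~\ref{prop-fock}. Put
\[
p=Pf,\qquad q=Qf,\qquad y=1_{\R\setminus I}\,p=-1_{\R\setminus I}\,q.
\]
Then $C_If=p-y$ and $(1-C_I)f=q+y$, so that
\[
\Delta_R(X)=\tilde\omega(X\psi(p_R))-\tilde\omega(\psi(q_R)X)-\tilde\omega(\{X,\psi(y_R)\}).
\]
On $\cF$, both $\psi(p_R)$ and $\psi(q_R)^*$ act as annihilation operators whose arguments tend to zero weakly. Hence they tend to zero strongly. By the Cauchy--Schwarz inequality, the first two terms tend to zero uniformly in $X$. The odd element $X$ anticommutes with all fields over $\fl$ supported outside $(aR-r,bR+r)$. So the last term is bounded by $2\|1_{(a-r/R,\,b+r/R)}\,y\|$. This tends to zero because $y$ vanishes on $I$.
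\end{proof}

By Lemma~\ref{le-mellin}, $\Lambda_I=(1-C_I)C_I^{-1}$ is a positive, injective, self-adjoint operator in $\fl(I)$. Let $\cD_I$ be the intersection of the domains of all its complex powers, a dense subspace. Then \eqref{exchange} takes the form of a KMS condition:
\begin{equation}\label{kms}
\la Y\,\Psi_\pm(f)\ra=\la\Psi_\pm(\Lambda_If)\,Y\ra,\qquad Y\in\cN(I),\ f\in\cD_I .
\end{equation}

\subsection{Proof of M\"obius invariance}\label{ssec-moebius}

For a smooth real function $\vp$ we put $D_\vp=\vp\,\partial_x+\vp'/2$.

\begin{proof}[Proof of Theorem~\ref{thm-moebius}]
Let $f_1,\dots,f_k\in\cD_I$. The function
\[
z\mapsto W_\sigma(\Lambda_I^zf_1,\dots,\Lambda_I^zf_k)
\]
is entire and bounded on vertical strips. Applying \eqref{kms} $k$ times, we see that it has period $1$. By Liouville's theorem it is constant. By density, $W_\sigma$ is thus invariant under the unitary group $\Lambda_I^{is}$ on all of $\fl(I)$. According to Lemma~\ref{le-mellin}, differentiation at $s=0$ gives
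\begin{equation}\label{ward}
\sum_{i=1}^kW_\sigma(f_1,\dots,D_\vp f_i,\dots,f_k)=0
\end{equation}
for $f_i\in C_0^\infty(I,\CC^n)$ and $\vp(x)=(x-a)(b-x)$. For fixed test functions we may vary $a$ and $b$ in open sets. Hence \eqref{ward} holds for every real polynomial $\vp$ of degree at most two and all $f_i\in C_0^\infty(\R,\CC^n)$.

Choose the sign of the matrix of $m$ such that $m_3x+m_4>0$ on $K$. The matrices in $SL_2(\R)$ with this property form an open set containing the identity. It is connected, because the admissible lower rows form a convex cone and the upper rows belonging to a given lower row form a line. Join the identity to $m$ by a smooth path $m^s$ in this set. For smooth $f$ supported in $K$ we have
\[
\frac d{ds}\,u(m^s)f=-D_{\vp_s}u(m^s)f,
\]
where $\vp_s=\dot m^s\circ(m^s)^{-1}$ is a polynomial of degree at most two. By \eqref{ward}, $W_\sigma(u(m^s)f_1,\dots,u(m^s)f_k)$ does not depend on $s$. The result extends to $\fl(K)$ by continuity.
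\end{proof}

\section{The gluing condition}\label{sec-gluing}

\subsection{Consequences of the exchange relation}

Let $E$ be the projection of $\widehat\cK$ onto $\cK$.

\begin{lemma}\label{le-sep}
Suppose that $Y\in\cN(I')$ for all bounded open intervals $I'\supset I$, and that $Y\Oi=0$. Then $EYE=0$.
\end{lemma}

\begin{proof}
Let $X,X'$ be products of fields $\Psi_\pm(f)$ with $f\in\cD_{I'}$. By \eqref{kms} there is another such product $\tilde X$ with $\la X'YX\ra=\la\tilde XX'Y\ra=0$. By continuity, $\la X'YX\ra=0$ for test functions in $\fl(I')$. Now let $I'$ increase to $\R$.
\end{proof}

Let $\cM(I)$ be the von Neumann algebra on $\cK$ generated by $\Psi_\pm(f)$, $f\in\fl(I)$. Each of its elements is the restriction of an element of the von Neumann algebra which the same fields generate on $\widehat\cK$. The latter is contained in $\cN(I')$ for all $I'\supset I$. So \eqref{kms} holds for $Y\in\cM(I)$, and $\Oi$ is separating for $\cM(I)$.

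Let $\cK_\pm$ be the closed subspace generated from $\Oi$ by $\Psi_\pm$ alone. By Proposition~\ref{prop-limit}(i) it is a copy of $\cF$. Restriction to $\cK_\pm$ maps the von Neumann subalgebra of $\cM(I)$ generated by $\Psi_\pm$ normally onto $\cL(I)$. It is injective since $\Oi$ is separating. Its inverse is the representation $\iota_\pm$ of Theorem~\ref{thm-gluing}.

\begin{lemma}\label{le-support}
For $Y\in\cN(I)$ there is a unique $y\in\fl$ such that
\[
\la\{\Psi_+(g)^*,Y\}\ra=\la g,y\ra,\qquad g\in\fl .
\]
It satisfies $\|y\|^2\le\la\{Y^*,Y\}\ra$ and belongs to $\fl(I)$.
\end{lemma}

\begin{proof}
The existence of $y$ and the bound follow from the Cauchy--Schwarz inequality for the positive form $(X,Y)\mapsto\la\{X^*,Y\}\ra$. Proposition~\ref{prop-limit}(i) implies
\[
\la Y\Psi_+(g)\ra=\la\{\Psi_+(Qg),Y\}\ra,\qquad\la\Psi_+(g)Y\ra=\la\{\Psi_+(Pg),Y\}\ra .
\]
So \eqref{exchange} says that $\bar y$ is orthogonal to
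\[
QC_If-P(1-C_I)f=-1_{\R\setminus I}Pf,\qquad f\in\fl(I).
\]
Put $y_1=1_{\R\setminus I}\,\bar y$. Then $Py_1$ vanishes on $I$, and so does $Qy_1=y_1-Py_1$. Lemma~\ref{le-hardy} gives $y_1=0$.
\end{proof}

\subsection{Reparametrization of the incoming field}

By translation invariance it suffices to prove \eqref{gluing} for $I=(0,L)$. We fix a real $\vp\in C_0^\infty(I)$ with flow $\rho_s$, and we abbreviate
\[
u_s=u(\rho_s)=e^{-sD_\vp},\qquad G_\pm(s)=\iota_\pm(e^{isT(\vp)}).
\]
The action of $G_-(s)$ on the outgoing field is not yet known. The next lemma shows that it moves the right end of the localization region in the correct way.

\begin{lemma}\label{le-move}
Let $s\in\R$, $0<b\le L$ and $f\in\fl((0,b))$. Then $G_-(s)\Psi_+(f)G_-(s)^*$ is the restriction to $\cK$ of an element of $\cN((0,\rho_s(b)))$.
\end{lemma}

\begin{proof}
Choose an interval $I_0=(a_0,b_0)$ containing the support of $\vp$, with $0<a_0<b_0<L$. Conjugating $e^{isT(\vp)}$ with the dilation by $R$ on $\cF$, we get an even unitary in $\cL(RI_0)$ which implements $g_R\mapsto(u_sg)_R$. By Lemma~\ref{le-normal}, the representation of $\fL((0,\infty))$ on $\cH$ extends normally to $\cL((0,\infty))$. Let $Z_R$ be the image of that unitary, and put $Z_R'=\Ad w^-_{a_0R}(Z_R)$. By Lemma~\ref{le-moller}(ii), $\|Z_R-Z_R'\|\to0$. So both families define the same unitary $Z$ on $\widehat\cK$.

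Let $I'=(a',b')\supset I$. The operator $\tau_{-a'R}(Z'_R)$ lies in the weak closure of $\gamma_-(\fL(R(I_0-a')))$. By Lemma~\ref{le-moller}(ii), its distance from $\cB((0,|I'|R))$ tends to zero. Thus $Z\in\cN(I')$.

Let $X$ be a polynomial in fields over $\fl(I_0)$, and let $X_R$ be its dilate. Since $\omega\circ\gamma_-=\omega_0$,
\[
\|(Z_R'-\gamma_-(X_R))\Omega\|=\|(e^{isT(\vp)}-\pi_0(X))\Omega_0\|=\|(G_-(s)-\iota_-\pi_0(X))\Oi\| .
\]
The left side tends to $\|Z\Oi-\iota_-\pi_0(X)\Oi\|$ along the ultrafilter, and the middle term can be made arbitrarily small by the choice of $X$. Hence $Z\Oi=G_-(s)\Oi$. By Lemma~\ref{le-sep}, the compression of $Z$ to $\cK$ is $G_-(s)$. Both operators are unitary, so $\cK$ reduces $Z$.

The operator $Z_R$ is a strong limit of even elements of $\fL((0,\infty))$. It therefore commutes with all fields over $\fd\oplus\fl((-\infty,0))$, and
\[
Z_R\,\cB((-r,bR+r))\,Z_R^*=\cB\big((-r,R\rho_s(b+r/R))\big).
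\]
Here $R\rho_s(b+r/R)\le R\rho_s(b)+r\sup_x\partial_x\rho_s(x)$. Since $(\psi_+(f_R))$ is localized in $(0,b)$, it follows from \eqref{loc-in} that $(Z_R\psi_+(f_R)Z_R^*)$ is localized in $(0,\rho_s(b))$.
\end{proof}

\subsection{Equality of the stress tensors}

\begin{proof}[Proof of Theorem~\ref{thm-gluing}]
Write $G_\pm(s)=e^{isT_\pm}$. The vectors $\zeta_\pm=T_\pm\Oi\in\cK_\pm$ are copies of $T(\vp)\Omega_0$. They have equal norms and are orthogonal to $\Oi$. The bounded bilinear forms
\[
\kappa_\pm(f,g)=\la\Oi,\Psi_+(f)\Psi_+(g)\zeta_\pm\ra
\]
are therefore antisymmetric. Put $\Lambda=\Lambda_I$. For real $f,g\in\cD_I$ we consider the real functions
\[
F_\pm(s)=\big\la\{\Psi_+(g),\,G_\pm(s)\Psi_+(f)G_\pm(s)^*\}\big\ra .
\]

\smallskip
\emph{Step 1.} We claim that $F_\pm$ is differentiable at $0$, with
\begin{equation}\label{deriv}
F_\pm'(0)=i\,\kappa_\pm\big((1+\Lambda)f,(1+\Lambda)g\big).
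\end{equation}
Insert $G_\pm(s)=1+B$, where $B\in\cM(I)$. As $s\to0$, both $B$ and $B^*$ tend to zero strongly, and
\[
B\Oi=is\zeta_\pm+o(s),\qquad B^*\Oi=-is\zeta_\pm+o(s).
\]
Each of the two terms containing both $B$ and $B^*$ is bounded by $\|f\|\,\|B^*\Oi\|\,\|B^*\Psi_+(g)\Oi\|=o(s)$. In the four terms containing one of them, we use \eqref{kms} to move the fields to the left. Up to errors $o(s)$ this gives
\begin{align*}
\la\Psi_+(g)B\Psi_+(f)\ra&=is\,\kappa_\pm(\Lambda f,g),&
\la\Psi_+(g)\Psi_+(f)B^*\ra&=-is\,\kappa_\pm(g,f),\\
\la B\Psi_+(f)\Psi_+(g)\ra&=is\,\kappa_\pm(\Lambda f,\Lambda g),&
\la\Psi_+(f)B^*\Psi_+(g)\ra&=-is\,\kappa_\pm(\Lambda g,f).
\end{align*}
Summing and using antisymmetry, we obtain \eqref{deriv}.

\smallskip
\emph{Step 2.} We show that $\zeta_+=\zeta_-$. By Lemmas~\ref{le-support} and~\ref{le-move}, the formula
\[
\la g,A_sf\ra=\big\la\{\Psi_+(g)^*,\,G_-(s)\Psi_+(f)G_-(s)^*\}\big\ra
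\]
defines a real contraction $A_s$ on $\fl(I)$ which maps $\fl((0,b))$ into $\fl((0,\rho_s(b)))$. It is weakly continuous in $s$, and $A_0=1$. The contraction $u_s^{-1}A_s$ leaves every $\fl((0,b))$ invariant. For real $f$ this implies
\begin{equation}\label{causal}
\la1_{(b,L)}f,u_s^{-1}A_sf\ra=\la1_{(b,L)}f,u_s^{-1}A_s1_{(b,L)}f\ra\le\la1_{(b,L)}f,f\ra .
\end{equation}

Fix a canonical basis vector $\mathsf e$ of $\CC^n$, put $v(x)=\log(x/(L-x))$, and define
\[
f_p(x)=v'(x)^{1/2}\,e^{-v(x)^2+p\,v(x)}\,\mathsf e,\qquad p\in\R .
\]
These functions lie in $\cD_I$ by Lemma~\ref{le-mellin}. Take $f=f_p$ and $g=f_q$ with $q>p$. Then $g=\theta f$, where $\theta=e^{(q-p)v}$ is increasing and tends to $0$ at $x=0$. Multiplying \eqref{causal} by $\theta'(b)$ and integrating over $b\in I$, we find
\[
\la u_sg,A_sf\ra\le\la g,f\ra,\qquad s\in\R,
\]
with equality at $s=0$. The left side equals $F_-(s)+\la(u_s-1)g,A_sf\ra$. It is differentiable at $0$, because $g$ is smooth on $I$. Its derivative vanishes, that is, $F_-'(0)=\la D_\vp g,f\ra$. On the other hand $F_+(s)=\la g,u_sf\ra$, so that $F_+'(0)=\la D_\vp g,f\ra$ as well.

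By \eqref{deriv} and antisymmetry, $\kappa_+$ and $\kappa_-$ agree on all pairs of the vectors $(1+\Lambda)f_p$. In the variable $v$ these are multiples of all translates of one function, whose Fourier transform vanishes nowhere. So they are total in $L^2(I)\mathsf e$. We conclude that $\zeta_--\zeta_+$ is orthogonal to $\Psi_+(f)\Psi_+(g)\Oi$ for all $f,g\in L^2(I)\mathsf e$, and it is also orthogonal to $\Oi$. By Lemma~\ref{le-hardy}, $QL^2(I)$ is dense in $QL^2(\R)$. Hence $\zeta_--\zeta_+$ is orthogonal to every two-particle vector of $\cK_+$ with both particles in the same channel. The vector $\zeta_+$ is a sum of such vectors. Therefore
\[
\|\zeta_-\|^2=\|\zeta_+\|^2+\|\zeta_--\zeta_+\|^2 .
\]
Since $\|\zeta_-\|=\|\zeta_+\|$, we get $\zeta_-=\zeta_+$.

\smallskip
\emph{Step 3.} Let $X$ be a polynomial in the fields $\Psi_+(f)$ with $f\in C_0^\infty((-1,0),\CC^n)$. The operators $G_\pm(s)$ are strong limits of even polynomials in $\Psi_\pm(g)$, $g\in\fl(I)$. By \eqref{car} and Proposition~\ref{prop-limit}(ii), they both commute with $X$. So $X\Oi$ lies in the domains of $T_+$ and $T_-$, and
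\[
T_-X\Oi=X\zeta_-=X\zeta_+=T_+X\Oi .
\]
By Lemma~\ref{le-core}, these vectors form a core for the self-adjoint operator $T_+|_{\cK_+}$. Hence $T_-$ extends $T_+|_{\cK_+}$, and $G_-(-s)G_+(s)\Oi$ has derivative zero. Thus $G_+(s)\Oi=G_-(s)\Oi$. As $\Oi$ is separating for $\cM(I)$, this proves \eqref{gluing}.
\end{proof}

\appendix

\section{Some properties of the free chiral field}\label{app}

\begin{lemma}\label{le-hardy}
A tempered distribution whose Fourier transform is supported in $[0,\infty)$ or in $(-\infty,0]$, and which vanishes on an open interval, is zero. Consequently, for every open interval $J$, the space $QC_0^\infty(J)$ is dense in $QL^2(\R)$ and in the Sobolev space $QH^1(\R)$.
\end{lemma}

\begin{proof}
Such a distribution is the boundary value of a function holomorphic in a half-plane, so the first claim follows from the reflection principle. A continuous functional on $QL^2$ or $QH^1$ is given by a distribution of this kind. If it annihilates $QC_0^\infty(J)$, then the distribution vanishes on $J$.
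\end{proof}

The following computation is well known; see, e.g., \cite{Wa}.

\begin{lemma}\label{le-mellin}
Let $I=(a,b)$ and $v(x)=\log\frac{x-a}{b-x}$. Identify $L^2(\R,\CC^n;dv)$ with $\fl(I)$ by $\phi\mapsto(v')^{1/2}\,\phi\circ v$, and put $\xi=-i\partial_v$. Then
\[
C_I=(1+e^{-2\pi\xi})^{-1},\qquad\Lambda_I=e^{-2\pi\xi}.
\]
In particular, $\frac d{ds}\Lambda_I^{is}f\big|_{s=0}=-2\pi D_{1/v'}f$ for $f\in C_0^\infty(I,\CC^n)$, where $1/v'(x)=(x-a)(b-x)/(b-a)$.
\end{lemma}

\begin{proof}
The kernel of $P$ is $(2\pi i)^{-1}(y-x-i0)^{-1}$, and
\[
v'(x)^{1/2}v'(y)^{1/2}(y-x)=2\sinh\frac{v(y)-v(x)}2 .
\]
So $C_I$ is a convolution in $v$, with symbol
\[
\frac12+\frac1{4\pi}\int_\R\frac{\sin\xi w}{\sinh(w/2)}\,dw=\frac{1+\tanh\pi\xi}2 .
\]
Under the identification, $\partial_v$ corresponds to $D_{1/v'}$.
\end{proof}

We use the following standard facts about the stress tensor \cite{BS,CR}. Let $\vp\in C_0^\infty(\R)$ be real. The vector $T(\vp)\Omega_0$ is a sum of $n$ two-particle vectors, one for each channel. The operator $T(\vp)$ is essentially self-adjoint on the Wightman domain, which is generated from $\Omega_0$ by the fields with Schwartz test functions. On this domain
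\begin{equation}\label{Tcomm}
[T(\vp),\pi_0(\psi(f))]=\pi_0(\psi(iD_\vp f)).
\end{equation}
The even unitary $e^{isT(\vp)}$ implements $e^{-sD_\vp}=u(\rho_s)$. If $\vp$ is supported in $I$, it commutes with all fields over $\fl(\R\setminus I)$. By twisted duality \cite{Ar,BJL} it then belongs to $\cL(I)$.

\begin{lemma}\label{le-core}
For every open interval $J$, the vectors $\pi_0(X)\Omega_0$, where $X$ is a polynomial in fields with test functions in $C_0^\infty(J,\CC^n)$, form a core for $T(\vp)$.
\end{lemma}

\begin{proof}
By Wick ordering, this space is spanned by the vectors
\[
\pi_0\big(\psi(Qf_1)\cdots\psi(Qf_k)\big)\Omega_0,\qquad f_i\in C_0^\infty(J,\CC^n).
\]
With Schwartz functions $f_i$, the same vectors span the Wightman domain. Since $e^{isT(\vp)}$ implements $e^{-sD_\vp}$, such a vector lies in the domain of $T(\vp)$ whenever all $Qf_i\in H^1$, and $T(\vp)$ acts on it by the Leibniz rule according to \eqref{Tcomm}. It therefore depends continuously on $Qf_i\in H^1$ in the graph norm. Now apply Lemma~\ref{le-hardy}.
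\end{proof}

\end{document}
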